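# On the Sine-Gordon Hamiltonian in Fock Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the sine-Gordon Hamiltonian can be defined on the Hilbert space of the free field by subtracting a divergent constant. This is possible if and only if $\beta^2<6\pi$. Below this threshold we describe the domain and the action of the Hamiltonian by an exponential dressing, and we prove norm resolvent convergence of the cutoff operators for every coupling strength. For $\beta^2\ge 6\pi$ no choice of constants gives even a strong resolvent limit along a subsequence. The results hold for the massive model on the line and for the massless model on the circle. As an application we construct the causal infinite-volume dynamics of the massive model for all $\beta^2<6\pi$.

## 1 Introduction

Schmidt [Sch19], continuing joint work with Lampart [LS19], used abstract interior-boundary conditions (IBCs) to construct Hamiltonians for particles coupled linearly to a Bose field. The idea is to prescribe the singular part $G\psi$ of a vector $\psi$, to require that $(1-G)\psi$ lies in the domain of the free operator $L$, and to complete a square:
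$$H=(1-G)^*L(1-G)+T .$$
The divergence is confined to a constant that has been removed from $T$, and self-adjointness becomes a matter of relative bounds. Lampart [Lam23] iterated the construction to reach subcritical polaron models of arbitrary order. In these models bosons are created one at a time, and only by a particle. Here we give a similarly direct description, by an exponential dressing, for a local relativistic field theory, whose interaction creates any number of bosons from the vacuum.

The formal Hamiltonian of the sine-Gordon model in one space dimension is
$$H_0+\int g(x):\!\cos\beta\phi(x)\!:\,dx . \tag{1.1}$$
We consider two variants.

- In the *massive model on the line*, $H_0$ is the Klein–Gordon Hamiltonian of mass $m>0$ and $g$ is a spatial cutoff.
- In the *massless model on the circle*, $\phi$ is defined modulo $2\pi/\beta$. For constant $g$ this is the integrable sine-Gordon model in finite volume.

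The strength of the singularity is measured by the scaling dimension $\Delta:=\beta^2/4\pi$. For $\beta^2<4\pi$ no subtraction is needed, and a Hamiltonian on Fock space follows from the Feynman–Kac formula and Fröhlich's stability estimate [Frö76]. Local nets in Lorentzian signature were constructed in the same range by Bahns, Fredenhagen and Rejzner [BFR21]. At $\beta^2=4\pi$ the vacuum energy begins to diverge, and the massless model is equivalent to free fermions [Col75, BW24].

Beyond this point, the constructions known to us are Euclidean. Ultraviolet stability in finite volume holds for $\beta^2<8\pi$ [BGN82, NRS86, DH00]. For $\beta^2<6\pi$ there are convergent Mayer expansions [BK87] and a stochastic construction of the massive model in infinite volume [GM24]. Reconstruction from a Euclidean measure gives a Hamiltonian on an abstract Hilbert space. It does not tell us whether (1.1) acts on the free one, and the measure itself is singular with respect to the free measure once $\beta^2\ge4\pi$ [GM24]. Numerical Hamiltonian methods do work on the free Hilbert space [FRT98], and their divergences for $\Delta\ge1$ have been studied in perturbation theory [EI22]. To our knowledge, (1.1) has not been constructed on Fock space for any $\beta^2>4\pi$.

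We show that this can be done precisely for $\beta^2<6\pi$. Power counting suggests this value, since the first-order correction to the vacuum has finite norm exactly when $\Delta<3/2$. Both directions are proved here without a smallness assumption on $g$.

We now outline the construction. In the Schrödinger representation the interaction $V$ is a multiplication operator. We conjugate with a dressing $e^S$. For comparison with the operator $G=-L^{-1}a^*(V)$ of [Sch19] we write it in terms of the multiplication operator
$$G:=1-e^{S},\qquad S=\int_0^1e^{-tH_0}V\,dt+\text{(a term of second order)} .$$
The exponential accounts for the creation of several independent clusters of bosons. With a cutoff in place, completing the square gives
$$H_0+V-E=(1-G)^*L_S(1-G)+T=e^{-S}\,(H_0+\nabla S\cdot\nabla+T)\,e^{S},$$
where $L_S=\frac12\nabla^*e^{-2S}\nabla$. The domain condition, which resembles an IBC, says that $(1-G)\psi=e^S\psi$ lies in the domain of $H_0$. When the cutoff is removed, $\nabla S$ acquires infinite norm and $e^{\pm S}$ become unbounded. We show that $\nabla S\cdot\nabla+T$ nevertheless remains infinitesimally $H_0$-bounded in every $L^p$, $1<p<\infty$. Hypercontractivity then absorbs the factors $e^{\pm S}$.

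Several ingredients have a history. Exponential dressings go back to Friedrichs and Glimm [Gli68], and a similar substitution is used for singular stochastic equations in [HL15]. Our $S$ is a truncated Mayer series, and the dipole cancellation in its estimate is the one used in [BK87, GM24]. Hypercontractivity is a classical tool for field Hamiltonians [SH72]. The smoothing of the drift in Section 3.2 is related to the time-shifted Girsanov method [MRS22].

## 2 Assumptions and Theorems

On the line let $X=\mathbb R$ and $\omega=\sqrt{-\partial^2+m^2}$, and let $\mu$ be the centred Gaussian measure with covariance $(2\omega)^{-1}$. On the circle let $X=\mathbb R/2\pi\mathbb Z$ and $\omega=|\partial|$. There $\mu$ is the law of a uniformly distributed constant in $\mathbb R/(2\pi/\beta)\mathbb Z$ plus an independent Gaussian field with covariance $(2\omega)^{-1}$ on the complement of the constants.

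The Hilbert space is $\mathscr H=L^2(\mu)$, and the vacuum is the function $1$. We write $\mathbb E$ for the $\mu$-integral and $\|\cdot\|_p$ for the norm of $L^p=L^p(\mu)$. The gradient $\nabla$ is taken with respect to $\mathfrak h=L^2(X)$. The norm of $\mathfrak h$ is $|\cdot|$ and its bilinear product is $u\cdot v$. The free Hamiltonian is given by
$$\langle F,H_0F\rangle=\tfrac12\,\mathbb E|\nabla F|^2 .$$
This is $d\Gamma(\omega)$, plus the kinetic energy of the constant mode on the circle. Its domain in $L^p$ is denoted by $\mathcal D_p$.

Put $P_t=e^{-t\omega}$. On the line and on the circle, respectively, let
$$c(t,x)=\frac1{2\pi}K_0\big(m\sqrt{t^2+x^2}\big),\qquad c(t,x)=-\frac1{2\pi}\log\Big|2\sinh\frac{t+ix}2\Big| .$$
In both cases $-2\partial_tc$ is the positive integral kernel of $P_t$.

**Condition 2.1.**

a) The function $g\in L^\infty(X;\mathbb C)$ has compact support, and $\beta>0$.

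b) The function $\rho\in C_c^\infty(-1,1)$ is even and non-negative with integral one.

This condition is assumed throughout. For $\Lambda\ge1$ put $\rho_\Lambda(x)=\Lambda\rho(\Lambda x)$ and $c_\Lambda(t,\cdot)=\rho_\Lambda*\rho_\Lambda*c(t,\cdot)$. The value $\Lambda=\infty$ means $\rho_\Lambda=\delta$. For finite $\Lambda$ define
$$V_\Lambda=e^{\beta^2c_\Lambda(0,0)/2}\,\mathrm{Re}\int g(x)\,e^{i\beta\phi(\rho_\Lambda(\cdot-x))}\,dx,\qquad H_\Lambda=H_0+V_\Lambda .$$
The function $V_\Lambda$ is bounded, so $H_\Lambda$ is self-adjoint on $D(H_0)$. For real $g$ this is the cutoff version of (1.1). On the circle, $g(x)=g_0e^{inx}$ describes the sector with soliton number $n$.

**Theorem 2.2.** *Let $\beta^2<6\pi$. Let $S$ be the function of Proposition 3.5 and $B=\nabla S\cdot\nabla+T$ the operator of Proposition 3.8. For $1<p<2$, the operator*
$$H\psi=e^{-S}(H_0+B)\,e^{S}\psi,\qquad D(H)=\{\psi\in\mathscr H:\ e^S\psi\in\mathcal D_p,\ H\psi\in\mathscr H\}$$
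*is self-adjoint and bounded from below. It depends neither on $p$ nor on $\rho$. For every $p>2$ the space $e^{-S}\mathcal D_p$ is a core.*

A single counter term, of second order in $g$, relates $H$ to the cutoff operators.

**Proposition 2.3.** *Let $\beta^2<6\pi$ and*
$$E_\Lambda=-\frac12\int_0^1dt\iint\overline{g(x)}\,g(y)\,e^{\beta^2c_\Lambda(t,x-y)}\,dx\,dy .$$
*Then $H_\Lambda-E_\Lambda\to H$ in norm resolvent sense as $\Lambda\to\infty$.*

Once the counter term diverges, the domain condition is incompatible with finite free energy.

**Proposition 2.4.** *If $4\pi\le\beta^2<6\pi$ and $g\neq0$, then $D(H)\cap D(H_0^{1/2})=\{0\}$.*

The range of $\beta$ in these results is optimal.

**Theorem 2.5.** *Let $\beta^2\ge6\pi$ and $g\ne0$. There are no sequences $\Lambda_n\to\infty$ and $E_n\in\mathbb R$ such that $H_{\Lambda_n}-E_n$ converges in strong resolvent sense to a self-adjoint operator on $\mathscr H$.*

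For a bounded open interval $I\subset\mathbb R$, let $\mathfrak A(I)$ be the von Neumann algebra generated by the Weyl operators of the time-zero field and its momentum, with test functions in $C_c^\infty(I)$. Let $I_s$ be the open $s$-neighbourhood of $I$.

**Corollary 2.6.** *Let $\beta^2<6\pi$.*

- *On the circle, $H$ has compact resolvent, and every eigenvalue of $H_\Lambda-E_\Lambda$ converges to the corresponding eigenvalue of $H$.*
- *On the line, let $A\in\mathfrak A(I)$. Then $e^{itH}Ae^{-itH}$ belongs to $\mathfrak A(I_{|t|})$ and depends only on the restriction of $g$ to $I_{|t|}$. Hence every constant coupling $g_0\in\mathbb R$ defines a group $\Theta_t$ of automorphisms of the $C^*$-algebra generated by the $\mathfrak A(I)$. It commutes with translations, and $\Theta_t\mathfrak A(I)$ commutes with $\Theta_s\mathfrak A(I')$ whenever $\operatorname{dist}(I,I')>|t-s|$.*

Section 3 contains the proofs of Theorem 2.2 and Propositions 2.3 and 2.4. Corollary 2.6 is proved in Section 4 and Theorem 2.5 in Section 5. Three technical lemmas are proved in the Appendix.

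## 3 Construction of the Hamiltonian

Constants $C,c_0>0$ may depend on $\beta,m,g,\rho$ and on fixed exponents, but never on $\Lambda$.

We first collect the properties of the free semigroup. By Mehler's formula, $e^{-tH_0}F(\phi)$ is the average of $F(P_t\phi+\xi)$ over a Gaussian field $\xi$ with covariance $\int_0^tP_{2s}\,ds\ge tP_{2t}$. Differentiation and Gaussian integration by parts give, for $1<p<\infty$,
$$\nabla e^{-tH_0}F=P_te^{-tH_0}\nabla F,\qquad |\nabla e^{-tH_0}F|\le C_p\,t^{-1/2}\big(e^{-tH_0}|F|^p\big)^{1/p}. \tag{3.1}$$
The measure $\mu$ satisfies a logarithmic Sobolev inequality, by the Gaussian case, the case of the circle and tensorisation [Gro75; BGL14, Ch. 5]. We use three standard consequences. There is $\gamma>0$ such that
$$\|e^{-tH_0}F\|_{p'}\le\|F\|_p\qquad\text{if }p'-1\le e^{\gamma t}(p-1), \tag{3.2}$$
and for $q\ge2$,
$$\|F-\mathbb EF\|_2^2\le C\,\mathbb E|\nabla F|^2,\qquad \|F-\mathbb EF\|_q\le C\sqrt q\,\sup|\nabla F| . \tag{3.3}$$

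### 3.1 The dressing

Let $R$ be the diameter of $\operatorname{supp}g$. All differences $y$ of spatial variables below satisfy $|y|\le R$. On the circle, $|y|$ is the distance to $0$.

**Lemma 3.1.** *For $0\le t\le4$, $|y|\le R$ and every derivative $\partial^k$ of order $k=1,2$ in $(t,y)$,*
$$\Big|c_\Lambda(t,y)+\frac1{2\pi}\log(t+|y|+\Lambda^{-1})\Big|\le C,\qquad|\partial^kc_\Lambda(t,y)|\le C(t+|y|+\Lambda^{-1})^{-k}.$$

**Lemma 3.2.** *Let $F$ be a bounded function with values in a real Hilbert space, with $\nabla F$ bounded in Hilbert–Schmidt norm. Put $A_s=\nabla e^{-sH_0}F$. For $q\ge2$ and $s_0>0$,*
$$\|F\|_q^2\le\|e^{-s_0H_0}F\|_q^2+\int_0^{s_0}\Big(\sup\|A_s\|_{\rm HS}^2+(q-2)\sup\|A_s\|^2\Big)ds . \tag{3.4}$$
*For $q=2$ equality holds if the integrand is replaced by $\mathbb E\|A_s\|^2_{\rm HS}$. If $F$ is real valued, then*
$$\|F-\mathbb EF\|_q^2\le Cq\Big(\sup|A_1|^2+\int_0^1\sup|A_s|^2\,ds\Big). \tag{3.5}$$

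Call a family $(F_\Lambda)$ of such real functions *tame* if it has the following two properties:

- $|\nabla e^{-sH_0}F_\Lambda|\le Cs^{-a}$ for some $a<1/2$ and all $0<s\le1$;
- $\nabla e^{-sH_0}F_\Lambda$ converges in $L^2(\mu;\mathfrak h)$ as $\Lambda\to\infty$, for each such $s$.

In this case $\|F_\Lambda-\mathbb EF_\Lambda\|_q\le C\sqrt q$ by (3.5). The identity for $q=2$, the first inequality in (3.3) and dominated convergence show that $F_\Lambda-\mathbb EF_\Lambda$ is Cauchy in $L^2$. It therefore converges in every $L^q$, $q<\infty$.

We now introduce the building blocks of $S$, suppressing the index $\Lambda$. For $\zeta=(\sigma,t,x)$ with $\sigma=\pm1$ put
$$u_\zeta=P_t\rho_\Lambda(\cdot-x),\qquad e(\zeta)=e^{\beta^2c_\Lambda(2t,0)/2}\,e^{i\sigma\beta\phi(u_\zeta)},\qquad \zeta+s=(\sigma,t+s,x).$$
With $g_+=g$ and $g_-=\bar g$, we abbreviate
$$\int d\zeta=\frac12\sum_{\sigma}\int_0^1dt\int dx\,g_\sigma(x).$$
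Given several points $\zeta_j$, we write $e_j=e(\zeta_j)$, $u_j=u_{\zeta_j}$, $y_{ij}=x_i-x_j$ and $d_{ij}=t_i+t_j+|y_{ij}|$. We also set
$$\kappa_{ij}=u_i\cdot u_j=-2(\partial_tc_\Lambda)(t_i+t_j,y_{ij}).$$
Then $\nabla e_j=i\sigma_j\beta\,u_je_j$, and Mehler's formula gives
$$e^{-sH_0}\prod_je_j=\prod_{i<j}e^{-\sigma_i\sigma_j\beta^2[c_\Lambda(t_i+t_j,\,y_{ij})-c_\Lambda(t_i+t_j+2s,\,y_{ij})]}\ \prod_je(\zeta_j+s). \tag{3.6}$$
For opposite signs,
$$\mathbb E[e_1e_2]=e^{\beta^2c_\Lambda(t_1+t_2,\,y_{12})} . \tag{3.7}$$
For equal signs this expectation is the reciprocal of (3.7) on the line and zero on the circle.

Define
$$\Gamma_{12}=c_\Lambda(|t_1-t_2|,y_{12})-c_\Lambda(t_1+t_2,y_{12}),\qquad f_{12}=e^{-\sigma_1\sigma_2\beta^2\Gamma_{12}}-1,$$
$$S_1=\int e(\zeta)\,d\zeta,\qquad S_2=-\frac12\iint f_{12}\,e_1e_2\,d\zeta_1d\zeta_2,\qquad S_\Lambda=S_1+S_2-\mathbb E(S_1+S_2).$$
We also need
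$$R_1=e^{-H_0}V_\Lambda,\qquad R_2=-\int_{t_1=1}\int f_{12}\,e_1e_2\,d\zeta_2\,d\zeta_1,\qquad W=\nabla S_1\cdot\nabla S_2 .$$
In $R_2$ the $t_1$-integration is replaced by evaluation at $t_1=1$. All these functions are real.

**Lemma 3.3.** *For finite $\Lambda$, the operators $e^{\pm S_\Lambda}$ preserve $D(H_0)$, and*
$$e^{S_\Lambda}(H_\Lambda-E_\Lambda)e^{-S_\Lambda}=H_0+B_\Lambda,\qquad B_\Lambda=\nabla S_\Lambda\cdot\nabla+T_\Lambda,$$
*where*
$$T_\Lambda=R_1+(R_2-E_\Lambda)-W-\tfrac12|\nabla S_2|^2 . \tag{3.8}$$

*Proof.* By (3.6), $H_0e(\zeta)=-\partial_te(\zeta)$. Hence $H_0S_1=V_\Lambda-R_1$. With $\partial=\partial_{t_1}+\partial_{t_2}$, the product rule for $H_0$ gives
$$H_0(e_1e_2)=-\partial(e_1e_2)+\sigma_1\sigma_2\beta^2\kappa_{12}\,e_1e_2 .$$
Since $\partial\Gamma_{12}=\kappa_{12}$, we have $\partial f_{12}=-\sigma_1\sigma_2\beta^2\kappa_{12}(1+f_{12})$. Moreover $f_{12}=0$ if $t_1t_2=0$. Integration by parts therefore yields
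$$H_0S_2=\frac{\beta^2}2\iint\sigma_1\sigma_2\kappa_{12}\,e_1e_2\,d\zeta_1d\zeta_2-R_2=-\tfrac12|\nabla S_1|^2-R_2 .$$
Thus $S_\Lambda$, $|\nabla S_\Lambda|$ and $H_0S_\Lambda$ are bounded, and $e^{\pm S_\Lambda}$ preserve $D(H_0)$. The claim follows from
$$e^{S_\Lambda}H_0e^{-S_\Lambda}=H_0+\nabla S_\Lambda\cdot\nabla-H_0S_\Lambda-\tfrac12|\nabla S_\Lambda|^2. \qquad\square$$

For the rest of Section 3 assume $\Delta<3/2$, and fix $\alpha$ with $\max\{1,\Delta\}<\alpha<3/2$. Put
$$r=|t_1-t_2|+|y_{12}|,\qquad\tau=\min\{t_1,t_2\},\qquad w_{12}=\frac\tau r+\Big(\frac\tau r\Big)^{2\alpha-1}.$$
Call $(\zeta_1,\zeta_2)$ a *dipole* if $\sigma_1=-\sigma_2$ and $r<\tau$. Lemma 3.1 gives
$$|\Gamma_{12}|\le C\tau/r,\qquad -C\le\Gamma_{12}\le\frac1{2\pi}\log(1+2\tau/r)+C .$$
Since $\beta^2/2\pi=2\Delta$, it follows that
$$|f_{12}|\le Cw_{12}\,\frac\tau r\quad\text{for dipoles},\qquad|f_{12}|\le Cw_{12}\quad\text{otherwise}. \tag{3.9}$$
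Lemma 3.1 also gives $|\kappa_{ij}|\le C/d_{ij}$, and $|e(\zeta)|\le Ct^{-\Delta}\le Ct^{-\alpha}$ for $t\le2$.

**Lemma 3.4.** *For $1\le\nu<2$, $\varepsilon>0$ and $0<t_1\le1$,*
$$J_\nu(t_1):=\int_0^1dt_2\int_{|y_{12}|\le R}dy_{12}\;w_{12}\,t_2^{-\nu}\le C\,t_1^{2-\nu-\varepsilon}.$$

All $\mathfrak h$-valued integrals below are estimated in the same way. We fix the times $t_j$ and the differences $y_{ij}$, and apply to the remaining spatial integral the bound
$$\Big|\int h(x)\,P_t\rho_\Lambda(\cdot-x)\,dx\Big|\le|h| . \tag{3.10}$$
Here $h$ is bounded and supported in $\operatorname{supp}g$. If the integrand contains $u_1-u_2$ in place of a single $u_j$, we gain a factor $Cr/\tau$. Indeed, for $t_2\ge t_1$ the operator $P_{t_1}$ in (3.10) is replaced by a Fourier multiplier of modulus at most $r\,\omega e^{-t_1\omega}\le r/\tau$.

The resulting majorants will be integrable and independent of $\Lambda$. For positive times and $r>0$, the integrands converge in probability as $\Lambda\to\infty$. Dominated convergence then shows that each integral converges in $L^2$ to the same expression with $\Lambda=\infty$. In particular the limits do not depend on $\rho$.

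**Proposition 3.5.** *The families $S_1$, $S_2$ and $R_2$ are tame. The gradient $\nabla S_2$ is uniformly bounded and converges in $L^2(\mu;\mathfrak h)$. There is a function $S$ such that $S_\Lambda\to S$ and $e^{\pm S_\Lambda}\to e^{\pm S}$ in every $L^q$, $q<\infty$.*

*Proof.* By (3.6) and (3.10),
$$|\nabla e^{-sH_0}S_1|\le C\int_0^1(t+s)^{-\alpha}dt\le Cs^{1-\alpha},$$
and $\alpha-1<1/2$. Next,
$$\nabla S_2=-\frac{i\beta}2\iint f_{12}\,(\sigma_1u_1+\sigma_2u_2)\,e_1e_2\,d\zeta_1d\zeta_2 .$$
For dipoles, the gain $r/\tau$ cancels the extra factor in (3.9). Lemma 3.4 gives
$$|\nabla S_2|\le C\int_0^1t_1^{-\alpha}J_\alpha(t_1)\,dt_1\le C\int_0^1t_1^{2-2\alpha-\varepsilon}\,dt_1,$$
which is finite for small $\varepsilon$. In the same way $|\nabla R_2|\le CJ_\alpha(1)$. By (3.1), these two bounds persist after applying $e^{-sH_0}$. So all three families are tame.

Finally, $\|S_\Lambda\|_q\le C\sqrt q$ bounds every exponential moment of $S_\Lambda$ uniformly in $\Lambda$. This gives the convergence of $e^{\pm S_\Lambda}$. $\square$

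The gradient of $S_1$ has a limit only after smoothing. We need to know how its moments grow.

**Proposition 3.6.** *For $0<t\le1$, the vector $Z_t=P_t\nabla S_1$ converges in every $L^q(\mu;\mathfrak h)$, $q<\infty$. For $q\ge2$,*
$$\|Z_t\|_q\le C\,t^{1-\alpha}\big(1+\sqrt{qt}\big), \tag{3.11}$$
$$\|Z_t\|_4^2\le C\big(1+\Phi(t)\big),\qquad\Phi(t):=\int_0^2\frac{v^{2-2\Delta}}{v+t}\,dv . \tag{3.12}$$

*Proof.* We have
$$e^{-sH_0}Z_t=i\beta\int\sigma\,e(\zeta+s)\,u_{\zeta+t}\,d\zeta ,$$
so $|e^{-sH_0}Z_t|\le Cs^{1-\alpha}$ for $s\le1$. The gradient of this vector is the operator
$$A_s=-\frac{\beta^2}2\sum_\sigma\int_0^1P_{v+t}\,\rho_\Lambda\,M_{\sigma,v+s}\,\rho_\Lambda\,P_{v+s}\,dv .$$
Here $\rho_\Lambda$ acts by convolution, and $M_{\sigma,v}$ multiplies by $g_\sigma(x)e(\sigma,v,x)$. By Lemma 3.1, $|P_v\rho_\Lambda|^2\le C/v$. Using this on whichever side has the larger time, we obtain
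$$\|A_s\|\le C\int_s^2v^{-\Delta}dv,\qquad\|A_s\|_{\rm HS}\le C\int_s^2v^{-\Delta}(v+t)^{-1/2}dv .$$
In particular $\|A_s\|\le Cs^{1-\alpha}$ and $\|A_s\|_{\rm HS}\le Cs^{1-\alpha}t^{-1/2}$. Inequality (3.4) with $s_0=t$ gives (3.11).

For (3.12) take $s_0=1$ and use Hardy's inequality $\int_0^\infty(\int_s^\infty h)^2ds\le4\int_0^\infty v^2h(v)^2dv$. Convergence in $L^2$ follows from the identity for $q=2$ in Lemma 3.2 and dominated convergence. Together with (3.11), this gives convergence in $L^q$. $\square$

Without cutoff, $P_t\nabla S$ will denote the limit of $Z_t+P_t\nabla S_2$. It also satisfies (3.11).

### 3.2 The operators $T$ and $B$

The difficult term in (3.8) is $W$. It is not bounded uniformly in $\Lambda$, but it is tame.

**Proposition 3.7.** *The functions $T_\Lambda$ converge in every $L^q$, $q<\infty$, to a function $T$. Moreover $\|T_\Lambda\|_q\le C\sqrt q$ for $q\ge2$.*

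*Proof.* The terms $R_1$ and $|\nabla S_2|^2$ are uniformly bounded and converge in probability. The family $R_2$ is tame. By (3.7), for opposite signs and $t_1=1$,
$$f_{12}\,\mathbb E[e_1e_2]=e^{\beta^2c_\Lambda(1-t_2,\,y_{12})}-e^{\beta^2c_\Lambda(1+t_2,\,y_{12})}.$$
The first term contributes exactly $E_\Lambda$ to $\mathbb ER_2$. The second term and the terms with equal signs are bounded and convergent. Hence $\mathbb ER_2-E_\Lambda$ converges.

It remains to show that
$$W=\frac{\beta^2}2\iiint f_{12}\,\sigma_3(\sigma_1\kappa_{13}+\sigma_2\kappa_{23})\,e_1e_2e_3\,d\zeta_1d\zeta_2d\zeta_3$$
is tame and has a convergent mean.

*The kernel.* For a dipole, let $(t,x)$ lie on the segment between $(t_1,x_1)$ and $(t_2,x_2)$. Then $t+t_3+|x-x_3|\ge d_{13}/2$. Lemma 3.1 thus gives
$$|\kappa_{13}-\kappa_{23}|\le Cr\,d_{13}^{-2}\le C\frac r\tau\,d_{13}^{-1}.$$
Together with (3.9) we obtain, in all cases,
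$$|f_{12}|\,|\sigma_1\kappa_{13}+\sigma_2\kappa_{23}|\le Cw_{12}\,(d_{13}^{-1}+d_{23}^{-1}). \tag{3.13}$$

*The exponentials.* Let $0<s\le1$ and $\lambda_{ij}=1+s/(d_{ij}+\Lambda^{-1})$. By Lemma 3.1, the factor of the pair $(i,j)$ in (3.6) is comparable to $\lambda_{ij}^{-2\Delta\sigma_i\sigma_j}$. If all signs agree, the product of the three factors is bounded.

Otherwise one sign, say $\sigma_k$, differs from $\sigma_i=\sigma_j$. The product is then comparable to $(\lambda_{ik}\lambda_{jk}/\lambda_{ij})^{2\Delta}$. Since $d_{ij}\le d_{ik}+d_{jk}$, we have $\lambda_{ij}\ge\frac12\min\{\lambda_{ik},\lambda_{jk}\}$. In every case, therefore,
$$|e^{-sH_0}(e_1e_2e_3)|\le C\prod_k(t_k+s)^{-\alpha}\sum_{i<j}\Big(1+\frac{s^{2\alpha}}{d_{ij}^{2\alpha}}\Big).$$
Choose $a\in(0,1/2)$ and $b\in(0,1)$ with $a+b=\alpha$. This is possible because $\alpha<3/2$. Using $(t_k+s)^{-\alpha}\le s^{-a}t_k^{-b}$ and $d_{12}^2\ge t_1t_2$, we find
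$$|e^{-sH_0}(e_1e_2e_3)|\le Cs^{-a}\Big(t_3^{-b}t_1^{-\alpha}t_2^{-\alpha}+t_2^{-b}d_{13}^{-2\alpha}+t_1^{-b}d_{23}^{-2\alpha}\Big). \tag{3.14}$$

*The integrals.* Taking the gradient inserts the factor $i\beta\sum_j\sigma_ju_{\zeta_j+s}$. By (3.10), we have to integrate the product of (3.13) and (3.14) over $t_1,t_2,t_3,y_{12},y_{13}$. By the symmetry $1\leftrightarrow2$ it suffices to keep $d_{13}^{-1}$ in (3.13). Let $\varepsilon>0$ be small.

- For the first term, $d_{13}^{-1}\le t_3^{-\varepsilon}|y_{13}|^{\varepsilon-1}$ shows that $\int d_{13}^{-1}t_3^{-b}\,dt_3\,dy_{13}\le C$. What remains is $\int_0^1t_1^{-\alpha}J_\alpha(t_1)\,dt_1<\infty$.
- For the second term, $\int d_{13}^{-1-2\alpha}\,dt_3\,dy_{13}\le Ct_1^{1-2\alpha}$ and $t_2^{-b}\le t_2^{-1}$. What remains is $\int_0^1t_1^{1-2\alpha}J_1(t_1)\,dt_1\le C\int_0^1t_1^{2-2\alpha-\varepsilon}dt_1<\infty$.
- For the third term, $d_{13}^{-1}\le t_1^{-1}$ and $\int d_{23}^{-2\alpha}\,dt_3\,dy_{13}\le Ct_2^{2-2\alpha}\le Ct_2^{-1}$. What remains is $\int_0^1t_1^{-1-b}J_1(t_1)\,dt_1\le C\int_0^1t_1^{-b-\varepsilon}dt_1<\infty$.

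Thus $|\nabla e^{-sH_0}W|\le Cs^{-a}$, and $W$ is tame. The same majorant with $s=1$ shows that $\mathbb EW=\mathbb E\,e^{-H_0}W$ converges. $\square$

By (3.1), the operator $B_\Lambda(t):=B_\Lambda e^{-tH_0}$ acts as
$$B_\Lambda(t)F=(P_{t/2}\nabla S_\Lambda)\cdot e^{-tH_0/2}\nabla e^{-tH_0/2}F+T_\Lambda\,e^{-tH_0}F . \tag{3.15}$$
The right-hand side makes sense without cutoff, and we then denote it by $B(t)F$.

**Proposition 3.8.** *Let $1<p<\infty$. For each $t>0$, $B_\Lambda(t)\to B(t)$ in norm on $L^p$. Locally uniformly in $p$,*
$$\|B_\Lambda(t)\|_{L^p\to L^p}\le C_p\,\big(1+t^{1/2-\alpha}\big). \tag{3.16}$$
*The formula $B(H_0+\lambda)^{-1}=\int_0^\infty e^{-\lambda t}B(t)\,dt$ defines an operator $B:\mathcal D_p\to L^p$. For $\lambda\ge1$, the operators $B_\Lambda(H_0+\lambda)^{-1}$ converge in norm to $B(H_0+\lambda)^{-1}$, and their norms are at most $C_p\lambda^{\alpha-3/2}$.*

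*Proof.* For $t\le1$ define $p'$ by $p'-1=e^{\gamma t/2}(p-1)$, and $q$ by $1/q=1/p-1/p'$. Then $q\le C_p/t$. Hölder's inequality, (3.1) and (3.2) give
$$\|B_\Lambda(t)F\|_p\le\Big(C_p\,t^{-1/2}\|P_{t/2}\nabla S_\Lambda\|_q+\|T_\Lambda\|_q\Big)\|F\|_p .$$
By (3.11) and Proposition 3.7, the bracket is at most $C_p(t^{1/2-\alpha}+t^{-1/2})$. The same estimate applied to differences proves convergence. For $t\ge1$ use $B_\Lambda(t)=B_\Lambda(1)e^{-(t-1)H_0}$.

The function $t^{1/2-\alpha}$ is integrable at $0$ because $\alpha<3/2$. The remaining claims follow by taking Laplace transforms. The definition of $B$ is independent of $\lambda$, since $B$ is the limit of $B_\Lambda$ on $\mathcal D_p$. $\square$

### 3.3 Renormalisation and proof of Theorem 2.2

*Proof of Theorem 2.2 and Proposition 2.3.* By Lemma 3.3,
$$e^{-(H_\Lambda-E_\Lambda)}=e^{-S_\Lambda}\,\mathcal U_\Lambda\,e^{S_\Lambda},$$
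where $\mathcal U_\Lambda=e^{-(H_0+B_\Lambda)}$ is given by the Dyson series
$$\mathcal U_\Lambda=\sum_{n\ge0}(-1)^n\int_{t_0+\dots+t_n=1}e^{-t_0H_0}B_\Lambda(t_1)\cdots B_\Lambda(t_n)\,dt_1\cdots dt_n .$$

Put $p_\pm=1+e^{\pm\gamma/4}$, so that $p_-<2<p_+$. Write $B_\Lambda(t_j)=B_\Lambda(t_j/2)e^{-t_jH_0/2}$. The free semigroup now occurs for a total time of at least $1/2$. By (3.2), it raises the exponent step by step from $p_-$ to $p_+$. By (3.16), the integrand has norm at most $C^n\prod_{j\ge1}t_j^{1/2-\alpha}$ as an operator from $L^{p_-}$ to $L^{p_+}$.

The integral of this majorant over the simplex is $C^n\Gamma(\delta)^n/\Gamma(n\delta+1)$, where $\delta=3/2-\alpha>0$ and $\Gamma$ is Euler's function. This is summable. By dominated convergence, $\mathcal U_\Lambda$ converges in norm from $L^{p_-}$ to $L^{p_+}$.

By Proposition 3.5, $e^{S_\Lambda}:L^2\to L^{p_-}$ and $e^{-S_\Lambda}:L^{p_+}\to L^2$ also converge in norm. Hence $e^{-(H_\Lambda-E_\Lambda)}$ converges in norm on $\mathscr H$. In particular, $H_\Lambda-E_\Lambda$ is bounded from below uniformly for large $\Lambda$. By the continuous functional calculus, $(H_\Lambda-E_\Lambda+\lambda)^{-1}$ converges in norm for large $\lambda$. Call the limit $\mathcal R_\lambda$. It is a non-negative operator.

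Fix $p\in(1,2)$, and take $\lambda$ so large that the norms in Proposition 3.8 are less than $1/2$. Then $H_0+B+\lambda$ maps $\mathcal D_p$ bijectively onto $L^p$. Its inverse is the norm limit of $(H_0+B_\Lambda+\lambda)^{-1}$. Passing to the limit in Lemma 3.3 gives
$$e^S\,\mathcal R_\lambda=(H_0+B+\lambda)^{-1}e^S\qquad\text{as maps from }\mathscr H\text{ to }L^p. \tag{3.17}$$
The right-hand side is injective. So $\mathcal R_\lambda=(H'+\lambda)^{-1}$ for a self-adjoint operator $H'$ that is bounded from below, and $H'$ is the norm resolvent limit of $H_\Lambda-E_\Lambda$.

By (3.17), $\psi=\mathcal R_\lambda\chi$ holds if and only if $e^S\psi\in\mathcal D_p$ and $(H_0+B+\lambda)e^S\psi=e^S\chi$. This says that $H'=H$. Since $H'$ does not depend on $p$, and $S$ and $B$ do not depend on $\rho$, the operator $H$ depends on neither.

Finally let $p>2$. The description of $D(H)$ shows that $e^{-S}\mathcal D_p\subset D(H)$. For large $\lambda$, the operator $H+\lambda$ maps this space onto $e^{-S}L^p$, which is dense in $\mathscr H$. It is therefore a core. $\square$

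### 3.4 Regularity of domain vectors

If $g\neq0$, continuity of translations in $L^2$ gives $\delta\in(0,1)$ such that
$$\mathrm{Re}\int\overline{g(x)}\,g(x+y)\,dx\ge\tfrac12|g|^2\qquad\text{for }|y|\le\delta . \tag{3.18}$$

*Proof of Proposition 2.4.* Put $Q_t=|Z_t|^2$. We first show that, without cutoff, $\sup_nQ_{1/n}=\infty$ almost surely. For finite $\Lambda$,
$$Q_t=-\beta^2\iint\sigma_1\sigma_2\,(u_{\zeta_1+t}\cdot u_{\zeta_2+t})\,e_1e_2\,d\zeta_1d\zeta_2 .$$
The product in brackets is non-negative and at most $C/d_{12}$.

We compute $\mathbb EQ_t$ from (3.7) and let $\Lambda\to\infty$. The terms with equal signs and the region $|y_{12}|>\delta$ contribute $O(1)$, uniformly in $t$. In the remaining region we use (3.18) and keep only the part where $|y_{12}|\le v:=t_1+t_2\le\delta$. There the explicit kernel of $P_{v+2t}$ is at least $c_0/(v+2t)$. We obtain
$$\mathbb EQ_t\ge c_0\int_0^\delta\frac{v^{2-2\Delta}}{v+2t}\,dv-C\ge c_0'\,\Phi(t)-C' .$$
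This diverges as $t\to0$, because $\Delta\ge1$. By (3.12), the functions $Y_t=Q_t/\mathbb EQ_t$ are bounded in $L^2$ for small $t$.

Next consider $\nabla e^{-H_0}Q_t$ for finite $\Lambda$. For opposite signs, (3.6) gives $|e^{-H_0}(e_1e_2)|\le Cd_{12}^{-2\alpha}$, and the difference $u_{\zeta_1+1}-u_{\zeta_2+1}$ contributes a factor $Cr\le Cd_{12}$. For equal signs, $|e^{-H_0}(e_1e_2)|\le C$. Hence
$$|\nabla e^{-H_0}Q_t|\le C\int\big(d_{12}^{-2\alpha}+d_{12}^{-1}\big)\,dt_1\,dt_2\,dy_{12}\le C .$$
By (3.3), $\|e^{-H_0}(Q_t-\mathbb EQ_t)\|_2\le C$, and this bound survives the limit $\Lambda\to\infty$. The range of $e^{-H_0}$ is dense, so $Y_t\to1$ weakly in $L^2$. The set $N_K=\{\sup_nQ_{1/n}\le K\}$ therefore has measure
$$\mu(N_K)=\lim_{n\to\infty}\mathbb E[1_{N_K}Y_{1/n}]=0 .$$

Now let $\psi\in D(H)\cap D(H_0^{1/2})$ and $F=e^S\psi$. Then $F\in\mathcal D_p$ for $1<p<2$, so $|\nabla F|\in L^p$ by (3.1). Apply the product rule to $e^{S_\Lambda}\psi$ and let $\Lambda\to\infty$. Since $P_t\nabla$ is closable on $L^p$, we get
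$$P_t\nabla F=e^S\big(P_t\nabla\psi+\psi\,P_t\nabla S\big).$$
Thus, almost surely and for all $n$,
$$|\psi|\,|Z_{1/n}|\le e^{-S}|\nabla F|+|\nabla\psi|+C|\psi| .$$
The right-hand side is finite and $\sup_n|Z_{1/n}|=\infty$. Hence $\psi=0$. $\square$

## 4 Proof of Corollary 2.6

On the circle, $H_0$ has compact resolvent and $V_\Lambda$ is bounded. The first statement therefore follows from Proposition 2.3.

On the line we follow the strategy of Glimm and Jaffe [GJ68]. The cutoff interaction is not strictly local, so we add an estimate of Lieb–Robinson type [LR72]. We use two standard facts about the free field. The algebras of disjoint intervals commute, and $\Theta_t^0=\operatorname{Ad}e^{itH_0}$ maps $\mathfrak A(I)$ into $\mathfrak A(I_{|t|})$.

Put $\ell=1/\Lambda$ and write $V_\Lambda=\int\mathsf v(x)\,dx$. Then $\mathsf v(x)\in\mathfrak A((x-\ell,x+\ell))$ and $\|\mathsf v(x)\|\le C\Lambda^\Delta$. Let $A\in\mathfrak A(I)$ and $t\ge0$; negative times are treated in the same way.

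Put $A(t)=e^{itH_\Lambda}Ae^{-itH_\Lambda}$ and $A_0(t)=\Theta_t^0(A)$. For $n\ge1$ define $A_n$ by
$$A_n(t)=\Theta^0_t(A)+i\int_0^t\Theta^0_{t-s}\big([V_n(s),A_n(s)]\big)\,ds,\qquad V_n(s)=\int_{I_{s+(2n-1)\ell}}\mathsf v(x)\,dx .$$
Iterating this equation shows that $A_n(t)\in\mathfrak A(I_{t+2n\ell})$. It also shows that $A_n(t)$ depends only on the restriction of $g$ to $I_{t+2n\ell}$.

By Duhamel's formula,
$$\epsilon_n(t):=\|A(t)-A_n(t)\|\le\int_0^t\big\|[V_\Lambda-V_n(s),A_n(s)]\big\|\,ds .$$
Only points $x\in I_{s+(2n+1)\ell}\setminus I_{s+(2n-1)\ell}$ contribute to the commutator. This set has measure $4\ell$, and for such $x$ the operator $\mathsf v(x)$ commutes with $A_{n-1}(s)$. With $K=C\Lambda^{\Delta-1}$ we conclude that
$$\epsilon_n(t)\le K\int_0^t\big(\epsilon_n(s)+\epsilon_{n-1}(s)\big)\,ds,\qquad\epsilon_0\le2\|A\| .$$
Gronwall's inequality and induction give
$$\epsilon_n(t)\le2\|A\|\,e^{-n+(1+e)Kt}.$$

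Fix $\eta>0$ and choose $n=\lfloor\eta\Lambda/2\rfloor$. Since $\Delta<2$, the bound tends to zero as $\Lambda\to\infty$. By Proposition 2.3, $A(t)$ converges strongly to $e^{itH}Ae^{-itH}$. This limit thus belongs to $\mathfrak A(I_{t+\eta})$ and depends only on the restriction of $g$ to $I_{t+\eta}$. The algebra $\mathfrak A(I)$ is generated by the algebras of relatively compact subintervals of $I$, so we may set $\eta=0$.

For $A\in\mathfrak A(I)$ define $\Theta_t(A)=e^{itH}Ae^{-itH}$, using any $g$ that equals $g_0$ on $I_{|t|}$. This does not depend on the choice of $g$. The group law, translation covariance and the stated commutativity follow at once. $\square$

## 5 The Range $\beta^2\ge6\pi$

We show that the cutoff dynamics moves the vacuum by a fixed amount in a time that tends to zero with the cutoff. Lemmas 3.1 and 3.2 and formulas (3.6), (3.7), (3.10) and (3.18) hold for every $\beta$.

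*Proof of Theorem 2.5.* Put $U=V_\Lambda-\mathbb EV_\Lambda$ and $\Sigma=\Lambda^{\Delta-1/2}$. We claim that for large $\Lambda$,
$$\|U\|_2\ge c_0\Sigma,\qquad\|U\|_4\le C\Sigma,\qquad\|H_0U\|_2\le C\Sigma^2,\qquad|\nabla U|^2\le C\Sigma^3 . \tag{5.1}$$

By (3.7),
$$\langle V_\Lambda,e^{-tH_0}V_\Lambda\rangle=\frac12\iint\overline{g(x)}\,g(y)\,e^{\beta^2c_\Lambda(t,x-y)}\,dx\,dy$$
plus, on the line, a term containing $e^{-\beta^2c_\Lambda}$. By Lemma 3.1, this extra term and its second $t$-derivative are bounded at $t=0$. The mean $\mathbb EV_\Lambda$ is also bounded. Setting $t=0$ and using (3.18), we get
$$\|U\|_2^2\ge c_0\int_{|y|\le\delta}(|y|+\Lambda^{-1})^{-2\Delta}dy-C .$$
This proves the first bound. Differentiating twice at $t=0$ gives
$$\|H_0U\|_2^2\le C\int(|y|+\Lambda^{-1})^{-2\Delta-2}dy\le C\Lambda^{2\Delta+1}.$$
Moreover, $|\nabla e^{-sH_0}U|\le C(s+\Lambda^{-1})^{-\Delta}$ for $0\le s\le1$. The second bound now follows from (3.5), and the case $s=0$ gives $|\nabla U|^2\le C\Lambda^{2\Delta}$. Since $\Delta\ge3/2$, we have $\Lambda^{\Delta+1/2}\le\Sigma^2$ and $\Lambda^{2\Delta}\le\Sigma^3$. This proves (5.1).

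The function $\psi_t=e^{-itU}$ belongs to $D(H_0)$, and
$$H_0\psi_t=\Big(-it\,H_0U+\frac{t^2}2|\nabla U|^2\Big)\psi_t .$$
Duhamel's formula and Taylor's theorem give
$$\|e^{-it(H_0+U)}1-\psi_t\|_2\le\int_0^t\|H_0\psi_s\|_2\,ds,\qquad\|\psi_t-1+itU\|_2\le\frac{t^2}2\|U\|_4^2 .$$
Let $\Pi$ be the projection onto the orthogonal complement of $1$, and take $t=\vartheta/\Sigma$. Adding a constant to the Hamiltonian changes only a phase. By (5.1), for every real $E$,
$$\|\Pi\,e^{-it(H_\Lambda-E)}1\|_2\ge c_0\vartheta-C(\vartheta^2+\vartheta^3).$$
Fix $\vartheta>0$ so small that the right-hand side is positive.

Suppose $H_{\Lambda_n}-E_n$ converged in strong resolvent sense to a self-adjoint operator. The unitary groups would then converge strongly, uniformly on compact time intervals. Since $t_n=\vartheta\Lambda_n^{1/2-\Delta}\to0$, this would imply $e^{-it_n(H_{\Lambda_n}-E_n)}1\to1$, contradicting the last bound. $\square$

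For $6\pi\le\beta^2<8\pi$ the Euclidean theory still exists. Theorem 2.5 indicates that its Hamiltonian requires a change of representation, of the kind used for other models in [Gli68, FHV26]. We do not construct that representation here. Nor do we address Lorentz covariance of $\Theta_t$ or the existence of a vacuum state for it.

## A Appendix

*Proof of Lemma 3.1.* For $\Lambda=\infty$ the bounds follow from the explicit formulas for $c$. Let $\ell=1/\Lambda>0$.

If $t+|y|\ge4\ell$, the convolution with $\rho_\Lambda*\rho_\Lambda$ only involves points at which $t+|y|$ has changed by at most a factor of two. The bounds therefore carry over.

If $t+|y|\le4\ell$, the Fourier representation gives, for $k=1,2$,
$$|\partial^kc_\Lambda|\le C\int\omega(\xi)^{k-1}|\hat\rho(\ell\xi)|^2\,d\xi\le C\ell^{-k},$$
with a sum in place of the integral on the circle. The bound on $c_\Lambda$ itself follows by integrating its gradient from the point $(4\ell,0)$. $\square$

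*Proof of Lemma 3.2.* Put $F_s=e^{-sH_0}F$. Integration by parts gives
$$-\frac d{ds}\mathbb E|F_s|^q=\frac q2\,\mathbb E\Big[|F_s|^{q-2}\|A_s\|_{\rm HS}^2+(q-2)|F_s|^{q-4}|A_s^*F_s|^2\Big].$$
For $q=2$ this is the stated identity. For general $q$, Hölder's inequality gives
$$-\frac d{ds}\|F_s\|_q^2\le\sup\|A_s\|_{\rm HS}^2+(q-2)\sup\|A_s\|^2 .$$
Integration in $s$ proves (3.4). For (3.5), apply (3.4) to $F-\mathbb EF$ with $s_0=1$, and bound the first term by (3.3). $\square$

*Proof of Lemma 3.4.* In the region $r\le t_1/2$, the time $t_2$ is comparable to $t_1$ and $w_{12}\le C(t_1/r)^{2\alpha-1}$. Since $2\alpha-1<2$, this region contributes at most $Ct_1^{2-\nu}$.

In the region $r>t_1/2$ we have $\tau/r\le2$. Hence, for $0<\varepsilon<1$,
$$w_{12}\le C\,\frac\tau r\le C\min\{t_1,t_2\}\,t_1^{-\varepsilon/2}\,|y_{12}|^{\varepsilon/2-1}.$$
The integral over $|y_{12}|\le R$ is finite, and
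$$\int_0^1\min\{t_1,t_2\}\,t_2^{-\nu}\,dt_2\le Ct_1^{2-\nu-\varepsilon/2}. \qquad\square$$
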